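\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,titlesec}
\usepackage[margin=2.3cm]{geometry}
\setlist[enumerate]{topsep=2pt,noitemsep,label=\textup{(\roman*)}}
\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{.5em}{}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\swapnumbers
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
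\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
\textbf{\Large The Mumford--Tate conjecture and its adelic form\\[3pt] outside two families}
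\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quote}\small
\textbf{Abstract.} We prove the Mumford--Tate conjecture, with Serre's integral and adelic refinements, for every abelian variety whose adjoint Mumford--Tate group has no simple factor in two explicit families, which come from exterior powers and from spin representations. In these cases, which include all abelian varieties of dimension at most~$9$, the theorem of Cadoret and Moonen becomes unconditional. The main step is to show that the $\ell$-adic monodromy groups cannot lie inside a simple factor of the Mumford--Tate group as tensor products. For this we study the reductions, at one fixed prime, of a set of Hecke translates of the abelian variety.
\end{quote}

\section*{Introduction}

Throughout, $A$ denotes a $g$-dimensional abelian variety over a finitely generated subfield $k$ of~$\C$. We write $V=H_1(A(\C),\Q)$, we let $G\subset\GL(V)$ be the Mumford--Tate group, and $G_{\mathrm B}$ is its Zariski closure in $\GL(H_1(A(\C),\Z))$. Let $\rho=(\rho_\ell)$ be the Galois representation on the Tate modules, and $G_\ell$ the Zariski closure of the image of $\rho_\ell$ in $\GL(V_{\Q_\ell})$. We always take $k$ so large that the $G_\ell$ are connected. Then $G_\ell\subset G_{\Q_\ell}$ by \cite{De82}, and the Mumford--Tate conjecture predicts equality.

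Cadoret and Moonen \cite[Theorem~A]{CM} showed that if this conjecture holds for~$A$, then so do Serre's integral and adelic versions of it. Our purpose is to remove their hypothesis, which we achieve outside two families. Call a $\Q$-simple factor of $G^\ad$ \emph{exceptional} if its type, in the sense of \cite[2.3.8]{De79}, appears in the following table. A condition on the signature is understood to hold for every non-compact real factor.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
\text{type} & N=\binom ns,\ \ n\ge5,\ \ 2\le s\le n-2 & N=2^j,\ \ j\ge4\\ \hline
\mathrm A_{N-1} & n\ne2s,\ \text{signature }\bigl(\binom{n-1}{s-1},\binom{n-1}{s}\bigr) & j\text{ even, signature }(N/2,N/2)\\
\mathrm C_{N/2} & n=2s,\ s\text{ odd} & j\equiv1,2\bmod 4\\
\mathrm D^{\mathbb H}_{N/2} & n=2s,\ s\text{ even} & j\equiv0,3\bmod 4
\end{array}
\]

\begin{thmA}
Suppose that $G^\ad$ has no exceptional factor. Then $G_\ell=G_{\Q_\ell}$ for all~$\ell$. Moreover:
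\begin{enumerate}
\item the index of $\operatorname{Im}(\rho_\ell)$ in $G_{\mathrm B}(\Z_\ell)$ is bounded independently of~$\ell$, and for almost all~$\ell$ this image contains the homotheties $\Z_\ell^*$ and the commutator subgroup of $G_{\mathrm B}(\Z_\ell)$;
\item if $V$ is Hodge-maximal, then $\operatorname{Im}(\rho)$ is open in $G(\Af)$.
\end{enumerate}
\end{thmA}

Here Hodge-maximal means that the homomorphism $h\colon\mathbb S\to G_\R$ defining the Hodge structure does not lift along any non-trivial isogeny of connected $\Q$-groups. This condition is necessary for~(ii); see \cite[\S2]{CM}. The hypothesis of Theorem~A can often be read off from the dimension.

\begin{thmB}
The conclusions of Theorem~A hold in each of the following cases.
\begin{enumerate}
\item No simple factor of $A_\C$ has dimension divisible by $16$ or by a number $\binom ns$ with $n\ge5$ and $2\le s\le n-2$. In particular, they hold if all simple factors have dimension at most~$9$.
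\item $\End(A_\C)=\Z$, and $2g$ is not of the form $N^e$ with $e$ odd and with $N=\binom{2s}{s}$, $s\ge3$ odd, or $N=2^j$, $j\ge5$, $j\equiv1,2\bmod4$.
\end{enumerate}
\end{thmB}

Let us compare this with earlier work. Statements like Theorem~A(i) are known without any hypothesis if $G_{\mathrm B}$ is replaced by the integral closure of~$G_\ell$, through work of Serre, Wintenberger, Hui--Larsen \cite{HL} and Zywina \cite{Zy}. They give no information on $G_\ell$ itself. On the Mumford--Tate conjecture, Pink \cite[Thm.~5.14]{Pi} treated the case where $\End(A_\C)=\Z$ and $2g$ is neither an $e$-th power with $e>1$ odd, nor $\binom{2s}s$ with $s>1$ odd. Vasiu \cite[Thm.~1.3.4]{Va} treated the types $\mathrm B_n$ and $\mathrm D_n^\R$, the types $\mathrm C_n$ with $n$ odd, and certain cases of type $\mathrm A_n$ and $\mathrm D_n^{\mathbb H}$. Commelin \cite{Co} proved that the conjecture is stable under products. See also \cite{GH} for results in the presence of bad reduction.

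These arguments list the subgroups of $G$ that are allowed by Faltings's theorem and Hodge--Tate theory. In general they cannot exclude a tensor product such as $\SL_2\otimes\SL_2\otimes\SL_2\subset\Sp_8$, because such groups do occur, in this case for Mumford's fourfolds \cite{Mu}. To our knowledge even the case $g=4$ has remained open in the literature for this reason; cf.~\cite{No} and \cite[\S5]{CM}. Our main technical result disposes of tensor products, whatever the types of the factors.

\begin{thmC}
Suppose that $k$ is a number field and that $A$ is geometrically simple. Then there are infinitely many primes $\ell$ such that the image of $G_\ell$ in each simple factor of $G^\ad_{\Qbar_\ell}$ has a simple Lie algebra.
\end{thmC}

The idea is as follows. Suppose that two simple factors $J$ and $J'$ of $G_\ell$ map non-trivially to the same factor of~$G^\ad$. Fix a place $v$ with maximal Frobenius torus. There is a polynomial $t$ in the Frobenius at~$v$, with totally real coefficients, that commutes with $J$ but not with that factor. As $J$ is normalized by the Galois group, the Hecke translates of a power of $A$ by elements of $J$ retain the endomorphism $t$ at \emph{all} places above~$v$. Their reductions therefore lie on a subvariety with small monodromy. In a tower of level covers this allows us to construct a modular form of small weight that is $v$-adically very small at all these points. By the product formula it vanishes at a great many of them. This contradicts a zero estimate, which reflects the fact that $G$ is the Mumford--Tate group.

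The construction of the form belongs to the circle of ideas of the determinant method \cite{BP,HB}; \'etale covers were used to strengthen that method by Ellenberg, Lawrence and Venkatesh \cite{ELV}. The zero estimate adapts the technique of Edixhoven--Yafaev \cite{EY} and Klingler--Yafaev \cite{KY} of intersecting a subvariety with its Hecke translates. The passage from Theorem~C to Theorem~A follows the strategy of \cite{Va} and \cite{Co}. We do not prove the Mumford--Tate conjecture in full: the exceptional factors, which first occur in dimension~$10$, remain untreated. See Remark~\ref{rem:left}.

Section~\ref{sec:known} recalls the facts about $G_\ell$ that we use. In Section~\ref{sec:setup} we define the Hecke translates and reduce Theorem~C to two propositions. These are proved in Sections \ref{sec:aux} and~\ref{sec:zero}, which are independent of each other. Theorems A and~B are deduced in Section~\ref{sec:appl}.

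\section{Monodromy groups and Frobenius tori}\label{sec:known}

\subsection{}\label{ssec:facts}
Until the end of Section~\ref{sec:zero}, $k$ is a number field. We take $\Qbar\subset\C$ and fix for every $\ell$ an embedding $\Qbar\to\Qbar_\ell$, through which objects over $\Qbar$ are viewed over~$\Qbar_\ell$. Let $\cM$ be the $\Gal(\Qbar/\Q)$-orbit of the $G(\Qbar)$-conjugacy class of the Hodge cocharacter. The following results are known.
\begin{enumerate}[label=(\alph*)]
\item The group $G_\ell$ is reductive, and has the same commutant in $\End(V_{\Q_\ell})$ as $G_{\Q_\ell}$ \cite{Fa}. In particular, the irreducible constituents of $V_{\Qbar}$ remain irreducible under~$G_\ell$.
\item The groups $G_\ell$ and $G_{\Q_\ell}$ have the same connected centre \cite[Thm.~1.3.1]{Va}.
\item If $G_\ell=G_{\Q_\ell}$ for one $\ell$, then this holds for all~$\ell$ \cite[Thm.~4.3]{LP95}.
\item Every class in $\cM$ contains a cocharacter of $G_{\ell,\Qbar_\ell}$.
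\end{enumerate}
For~(d), take the Hodge--Tate cocharacters attached to the embeddings $k\to\Qbar_\ell$. As Hodge classes on abelian varieties are de Rham \cite{Bl}, these are conjugate in $G$ to the corresponding Galois conjugates of the Hodge cocharacter.

\subsection{}\label{ssec:frob}
By a theorem of Serre (see \cite{LP97} or \cite[\S2]{Zy}) there is a place $v$ of good reduction such that the set $\Omega\subset\Qbar$ of Frobenius eigenvalues generates a torsion-free group $\Phi$ whose rank is the common rank of the groups~$G_\ell$. Fix such a place, and a place $\bar v$ of $\Qbar$ above it. Let $p$ be the residue characteristic, $q$ the cardinality of the residue field, and $\pi$ the Frobenius endomorphism of the reduction. For $\ell\ne p$, the action $\pi_\ell$ of $\pi$ on $V_{\Q_\ell}$ generates a Zariski dense subgroup of a maximal torus $T_\ell\subset G_\ell$. Evaluation at $\pi_\ell$ identifies the character group of $T_\ell$ with~$\Phi$, and the weights on $V$ with~$\Omega$. If $\ell$ splits completely in $L=\Q(\Omega)$, then $T_\ell$ is split.

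Suppose $A$ is geometrically simple, and let $E$ be a maximal subfield of $\End(A)\otimes\Q$. Then $V_{\Qbar}=\bigoplus_\sigma V_\sigma$, with $\sigma$ running over the embeddings $E\to\Qbar$, and each $V_\sigma$ is irreducible under~$G$. The $E$-linear characteristic polynomial of $\pi_\ell$ has coefficients in $E$ and is independent of~$\ell$. So the sets $\Omega_\sigma\subset\Omega$ of weights on the $V_\sigma$ are independent of~$\ell$, and are Galois conjugate to one another.

\section{Hecke translates with a common endomorphism modulo $v$}\label{sec:setup}

\subsection{}\label{ssec:type}
In Sections \ref{sec:setup}--\ref{sec:zero} we assume that $A$ is a counterexample to Theorem~C. We may suppose that $A$ is principally polarized. The group $G_\ell$ is not a torus, so $L$ is a CM field. Choose a totally real field $F_1\supset L\cap\R$ over which the simply connected cover of $G^\der$ is a product of absolutely almost simple groups~$\cG_i$. Choose a totally real field $F\supset F_1$ with
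\begin{equation}\label{eq:degF}
[F:F_1]>8g^2.
\end{equation}
We consider primes $\ell\neq p$ that split completely in $LF$, and we write $\lambda$ for the prime of $F$ given by $\Qbar\to\Qbar_\ell$. Thus $F_\lambda=\Q_\ell$.

By \ref{ssec:facts}(a), the image of $G_\ell^\der$ in each $\cG_i^\ad$ is non-trivial. So for almost all these $\ell$ there are two distinct almost simple factors $J_\ell$ and $J'_\ell$ of $G^\der_\ell$, and an index $i_\ell$, such that both map non-trivially to $\cG_{i_\ell}^\ad$. Attach to $\ell$ the root system $\Psi\subset\Phi$ of~$J_\ell$, and the set $I$ of all $i$ for which $J_\ell\to\cG_i^\ad$ is non-trivial. Roots are ratios of elements of~$\Omega$, so there are finitely many possibilities for $(\Psi,I)$. Our primes have positive density. Hence there is a set $\cL$ of them, all with the same pair $(\Psi,I)$, such that
\begin{equation}\label{eq:thick}
\#\bigl(\cL\cap[1,D]\bigr)\ge D^{1/2}\quad\text{for $D=2^{2^j}$ and all $j$ in a set of positive upper density.}
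\end{equation}
The same argument works with the exponent $2/3$, so we are free to remove finitely many primes from~$\cL$. Put $\cG=\prod_{i\in I}\cG_i$.

Call two elements of $\Omega$ equivalent if their ratio lies in the group generated by~$\Psi$. As $\bar\chi=q/\chi$ for $\chi\in\Omega$, complex conjugation permutes the equivalence classes. Choose a function $\Omega\to L$ that commutes with complex conjugation and whose non-empty fibres are the classes. By Lagrange interpolation it is given by a polynomial $P$ with coefficients in $L\cap\R\subset F_1$. For $\ell\in\cL$ let $t_\ell=P(\pi_\ell)\in\End(V_{\Q_\ell})$.

\begin{lemma}\label{lem:t}
\begin{enumerate}
\item The operator $t_\ell$ commutes with $J_\ell$, but not with~$\cG$.
\item For every $\sigma$ and every equivalence class $C\subset\Omega$ there is a $p$-adic valuation $w$ of $\Qbar$ that does not take both values $0$ and $w(q)$ on $\Omega_\sigma\cap C$.
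\end{enumerate}
\end{lemma}

\begin{proof}
(i) The root groups of $J_\ell$ preserve the eigenspaces of~$t_\ell$, which gives the first claim. Take a root vector of $J'_\ell$, for a root~$\beta$. Its component in $\operatorname{Lie}\cG_{i_\ell}$ is non-zero and has weight $\beta$ under~$T_\ell$. So this component maps some weight space $V_\chi$ non-trivially to $V_{\chi\beta}$. Since $\chi$ and $\chi\beta$ are inequivalent, it does not commute with~$t_\ell$.

(ii) The rank of the image of $G_\ell^\der$ in $\GL(V_\sigma)$ is the rank of the group generated by the ratios of elements of~$\Omega_\sigma$. By \ref{ssec:frob} it is independent of~$\sigma$. Taking $\sigma$ such that $\cG_{i_\ell}$ acts non-trivially on~$V_\sigma$, we see that it exceeds the rank of~$J_\ell$. So, for any~$\sigma$, we have $V_\sigma=V_1\otimes V_2$, where $V_1$ is an irreducible representation of $\operatorname{Lie}J_\ell$ and $V_2$ is an irreducible representation of the complementary ideal with at least two weights.

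If $\Omega_\sigma\cap C$ is non-empty, it is the set of weights on the tensor product of $V_1$ with one weight space of~$V_2$. Hence $\beta\cdot(\Omega_\sigma\cap C)\subset\Omega$ for some $\beta\ne1$ in~$\Phi$. This $\beta$ is a ratio of Weil $q$-numbers and is not a root of unity. By Kronecker's theorem, $w(\beta)\ne0$ for some $w$ above~$p$. As $w(\Omega)\subset[0,w(q)]$, the assertion follows.
\end{proof}

\subsection{}\label{ssec:Aprime}
To make $P(\pi)$ into an endomorphism we pass to a power of~$A$. The form $\Tr_{F/\Q}(\sum y_i^2)$ on $F^4$ is the sum of four copies of a positive definite rational form. By the four squares theorem it has an orthonormal $\Q$-basis. Let $M$ be the $\Z$-span of such a basis, and put $A'=A\otimes M$, with the product polarization. This is a principally polarized power of $A$, of dimension $g'=4g[F:\Q]$. We write $\Lambda=H_1(A'(\C),\Z)$, $\hat\Lambda=\Lambda\otimes\hat\Z$ and $V'=\Lambda_\Q=(V\otimes F)^4$. The algebra $E\otimes F$ acts on $A'$ up to isogeny. The group $\bG=\Res_{F/\Q}\cG$ acts symplectically on $V'$ with finite kernel, and commutes with $E\otimes F$. The group $G$ acts diagonally on $V'$ and normalizes the image of~$\bG$.

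After multiplying $P$ by a positive integer, $t=P(\pi)$ is an endomorphism of the reduction $\bar A'$ of~$A'$. Through $\bar v$ it acts on the prime-to-$p$ Tate module of~$A'$. For $\ell\in\cL$, its action on the $\lambda$-component of $V'_{\Q_\ell}$ is~$t_\ell$.

Fix a prime $r\in\cL$, and an integer $n_0\geq2$ with $r^{2n_0}>4\Tr(tt^\dagger)$, where $\dagger$ is the Rosati involution. There are $[F:F_1]$ primes of $F$ above $r$ with the same restriction to $F_1$ as the distinguished one, and Lemma~\ref{lem:t}(i) applies to the component at each of them. Therefore
\begin{equation}\label{eq:orbit}
\text{the orbit of $t\in\End(V'_{\Q_r})$ under conjugation by $\bG(\Q_r)$ has dimension $>8g^2$.}
\end{equation}

\subsection{}\label{ssec:S}
Let $X$ be the $\bG(\R)$-conjugacy class of the Hodge structure $h$ on~$V'$. It is a hermitian symmetric domain, holomorphically embedded in the Siegel space. Each $\cG_i$ is non-compact at some real place of~$F$, because no $\Q$-simple factor of $G^\ad$ is compact. Choose a neat compact open subgroup $K\subset\bG(\Af)$ that preserves $\hat\Lambda$, acts trivially on $\Lambda/r^{n_0}\Lambda$, and is a product over the $i\in I$ and the finite places of~$F$. Put $\Gamma=\bG(\Q)\cap K$. By strong approximation,
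\[
S=\bG(\Q)\backslash X\times\bG(\Af)/K=\Gamma\backslash X=\prod_{i\in I}S_i
\]
is a connected variety, of dimension $d>0$, say.

For $n\ge0$ let $\cA_n$ be the moduli scheme of principally polarized abelian schemes of dimension $g'$ with a basis of the $r^{n_0+n}$-torsion that is symplectic up to a scalar. Fix a symplectic basis of~$\Lambda$. Sending $[h',a]$ to the Hodge structure $(V',h')$ with the lattice $V'\cap a\hat\Lambda$ defines a finite unramified morphism $S\to\cA_{0,\C}$. The point $x=[h,1]$ maps to~$A'$. The image is defined over~$\Qbar$, since it has a dense set of points isogenous to~$A'$. As $S$ is \'etale over the normalization of the image, it is defined over $\Qbar$ as well. We enlarge $k$ so that $S\to\cA_0$, the point $x$, and the action of $E\otimes F$ on the abelian scheme over $S$ are defined over~$k$. From now on $v$ is the place of this field below~$\bar v$; the meaning of $q$, $\pi$ and $t$ is unchanged.

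Let $\omega$ be the determinant of the Hodge bundle. We embed the Baily--Borel compactification of $S$ in a projective space by a power of~$\omega$. The degree of a closed subset of $S$ is the sum of the degrees of the closures of all its irreducible components.

In what follows, $c$ denotes a positive constant that depends only on the data fixed so far. Its value may change from one occurrence to the next.

\subsection{}\label{ssec:xm}
Fix $\alpha\in\Psi$. For $\ell\in\cL$, the coroot $\alpha^\vee$ of $J_\ell$ lifts to a cocharacter of $\cG_{F_\lambda}$ that is non-trivial on every factor. Put
\[
a_\ell=\alpha^\vee(\ell)\in\cG(F_\lambda)\subset\bG(\Af).
\]
Remove from $\cL$ the prime $r$ and finitely many others. We may then assume that $K_\lambda$ is hyperspecial, and that $\Lambda\otimes\Z_\ell$ is the sum of its intersections with the joint eigenspaces of $F$ and~$\pi_\ell$. The weights of $\alpha^\vee$ on $V$ are at most $2g$ in absolute value. Hence $\ell^{2g}a_\ell^{\pm1}$ preserves~$\Lambda\otimes\Z_\ell$, and $[K:K\cap a_\ell Ka_\ell^{-1}]\le\ell^c$.

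The letter $m$ will always denote a product of distinct primes in~$\cL$. We set
\[
a_m=\prod_{\ell\mid m}a_\ell,\qquad x_m=[h,a_m]\in S(\Qbar).
\]
The abelian variety corresponding to $x_m$ is related to $A'$ by an isogeny of degree at most~$m^c$ that is prime to~$pr$.

\begin{proposition}\label{prop:aux}
For every sufficiently large $n$ there is a closed subset $Y\subsetneq S$ of degree at most $c^n$ that contains all points $x_m$ with $m\le\exp(n^2)$.
\end{proposition}

\begin{proposition}\label{prop:zero}
There is a constant $\kappa$ and there are arbitrarily large $D$ such that no closed subset $Y\subsetneq S$ of degree at most $D$ contains all points $x_m$ with $m\le D^\kappa$.
\end{proposition}

These two statements contradict each other: given a large $D$ as in the second, apply the first with $n=\lfloor\log D/\log c\rfloor$. So Theorem~C follows once they are proved.

\section{An auxiliary modular form}\label{sec:aux}

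\subsection{}\label{ssec:models}
We regard the $\cA_n$ as schemes over the local ring $O_v$ of $k$ at~$v$. They are quasi-projective, with $\omega$ ample \cite[Ch.~V]{FC}. Let $\cS$ be the normalization of $\cA_0$ in~$S$. It is finite over~$\cA_0$ and has generic fibre~$S$. Since $\cS$ is normal, the action of $E\otimes F$ up to isogeny extends to the abelian scheme over~$\cS$ \cite[I.2.7]{FC}.

Let $\Delta$ and $U$ be the images of $K$ and of $\Gal(\Qbar/k)$ in $\GL(\Lambda\otimes\Z_r)$. The geometric monodromy group of $S$ is~$\Delta$, by strong approximation. Using the rational point~$x$, we see that the monodromy group of $\cS$ is $\Pi=\Delta U$. Write $\Delta_n$, $U_n$, $\Pi_n$ for the images of these groups modulo $r^{n_0+n}$. As $A'$ is a power of~$A$, we have $\#U_n\le c\,r^{4g^2n}$.

Let $\cS_n$ be the connected component of $\cS\times_{\cA_0}\cA_n$ that contains $x$ with the level structure given by the basis of~$\Lambda$. It is \'etale over~$\cS$, Galois with group~$\Pi_n$. Let $S^{(n)}$ be the component of $\cS_{n,\C}$ through the same point. It is a Galois cover of $S_\C$ with group $\Delta_n$, obtained by replacing $K$ with the kernel of $K\to\Delta_n$. In particular, it contains the point $x_{m,n}=[h,a_m]$ above~$x_m$.

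Let $\tau\in\Gal(\Qbar/k)$. The conjugate $\tau(x_{m,n})$ is the abelian variety isogenous to $A'$ with Tate module
\[
\rho(\tau)a_m\hat\Lambda=\rho(\tau)a_m\rho(\tau)^{-1}\hat\Lambda .
\]
It has good reduction at~$\bar v$, so $\tau(x_{m,n})$ specializes to a point of~$\cS_n$. For $\ell\mid m$, the element $\rho(\tau)a_\ell\rho(\tau)^{-1}$ acts on the $\lambda$-component of $V'_{\Q_\ell}$ through~$J_\ell$, because $J_\ell$ is normal in~$G_\ell$. It acts trivially on the other components. By Lemma~\ref{lem:t}(i) it commutes with~$t$. This is the point on which the proof rests, for it shows that
\begin{equation}\label{eq:key}
\text{$t$ is an endomorphism of the reduction of $\tau(x_{m,n})$, for all $m$, $n$ and $\tau$.}
\end{equation}
Its matrix with respect to the level structure is $u^{-1}tu$, where $u\in U$ is the image of~$\tau$. Note that $u\equiv1$ modulo~$r^{n_0}$.

Let $Z\subset\cS$ be the reduced Zariski closure of the reductions of all points $\tau(x_m)$.

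\begin{lemma}\label{lem:Z}
The endomorphisms in \eqref{eq:key} come from an endomorphism $t_Z$ of the abelian scheme over~$Z$. The scheme $Z$ is projective over~$\F_p$.
\end{lemma}

\begin{proof}
Over the special fibre of~$\cS$, consider the endomorphisms $\theta$ with $\Tr(\theta\theta^\dagger)=\Tr(tt^\dagger)$ that act on the level $r^{n_0}$ structure by the matrix of~$t$. They are parametrized by a finite unramified scheme. Two of them over the same geometric point differ by $r^{n_0}\theta'$ with $\Tr(\theta'\theta'^\dagger)<1$, by the choice of~$n_0$, so they are equal. Hence the parameter scheme is a closed subscheme. It contains~$Z$, which proves the first claim.

Let $R=(E\otimes F)[t]\subset\End(\bar A')\otimes\Q$; this is a product of number fields. Let $Z_1$ be an irreducible component of~$Z$, and $B$ the abelian variety over its function field. The reductions of the points $\tau(x_m)$ are $R$-linearly isogenous to~$\bar A'$, and those that lie on $Z_1$ are dense in it. So $R$ acts on $B$ up to isogeny. For a prime $\mathfrak p$ of $R$ above~$p$, the Newton polygon of the $\mathfrak p$-part of the $p$-divisible group is constant on a dense open subset of~$Z_1$. It is therefore the same for $B$ as for~$\bar A'$.

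Suppose that $Z_1$ is not proper. Then at some discrete valuation $B$ has semistable reduction with a non-trivial toric part. Let $R_1$ be a field factor of $R$ that acts non-trivially on the rational cocharacter group of this torus. The period lattice in Raynaud's uniformization has the same rational $R$-module structure as this cocharacter group. Consequently, for \emph{every} prime $\mathfrak p$ of $R_1$ above~$p$, the $\mathfrak p$-part of $B[p^\infty]$ has a non-zero multiplicative subgroup and a non-zero \'etale quotient. So it has both slopes $0$ and~$1$.

Choose an embedding $\phi\colon R_1\to\Qbar$ that induces the inclusion of~$F$. It induces an embedding $\sigma$ of~$E$, and $\phi(t)$ is the value of $P$ on some class~$C$. If $\mathfrak p$ is defined by $\phi$ and a valuation~$w$, the slopes of the $\mathfrak p$-part of $\bar A'[p^\infty]$ are the numbers $w(\chi)/w(q)$ with $\chi\in\Omega_\sigma\cap C$. This contradicts Lemma~\ref{lem:t}(ii). Thus $Z$ is proper and quasi-projective.
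\end{proof}

\subsection{}\label{ssec:Zn}
On $Z\times_\cS\cS_n$, the matrix of $t_Z$ with respect to the level structure is locally constant. Let $Z_n$ be the open and closed subscheme on which it is of the form $u^{-1}tu$ with $u\in U_n$. By \eqref{eq:key}, all points $\tau(x_{m,n})$ reduce into~$Z_n$.

In a geometric fibre of $Z_n\to Z$, the points with a given matrix form a torsor under the centralizer of this matrix in~$\Pi_n$, if there are any. This centralizer is conjugate to that of~$t$, so its order is at most $\#\Pi_n/\#(\Delta_n\cdot t)$. By \eqref{eq:orbit}, the orbit $\Delta\cdot t$ is an $r$-adic manifold of dimension at least $8g^2+1$, whence $\#(\Delta_n\cdot t)\ge c^{-1}r^{(8g^2+1)n}$. The \'etale morphism $Z_n\to Z$ therefore has degree at most
\begin{equation}\label{eq:delta}
\frac{(\#U_n)^2\,\#\Delta_n}{\#(\Delta_n\cdot t)}\le c\,r^{-n}\,\#\Delta_n .
\end{equation}

\begin{lemma}\label{lem:count}
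Let $\cI$ be the ideal of $Z$ in~$\cS$. Let $Z'\to Z$ be finite \'etale of degree at most~$\delta$, and let $\epsilon$ be a line bundle of finite order on~$Z'$. Then, for all $i,j\ge0$,
\[
\dim_{\F_p}H^0\bigl(Z',\,\epsilon\otimes\omega^j\otimes\cI^i/\cI^{i+1}\bigr)\le c\,\delta\,(1+i+j)^c .
\]
\end{lemma}

\begin{proof}
Let $Q=\operatorname{Proj}_Z\bigl((\bigoplus_i\cI^i/\cI^{i+1})[y]\bigr)$ be the projective completion of the normal cone. It is projective over~$\F_p$ by Lemma~\ref{lem:Z}. The sheaf $\cI^i/\cI^{i+1}$ injects into the direct image of $\cO_Q(i)$, compatibly with \'etale base change. So it suffices to prove the following. If $Q$ is a projective scheme over $\overline\F_p$, with a coherent sheaf $\mathscr F$ and line bundles $\cN_1$, $\cN_2$, then
\[
h^0(Q',\epsilon\otimes\mathscr F\otimes\cN_1^i\otimes\cN_2^j)=O\bigl(\delta(1+i+j)^{\dim Q}\bigr),
\]
uniformly in the finite \'etale covers $Q'\to Q$ of degree at most $\delta$ and in the line bundles $\epsilon$ of finite order on~$Q'$.

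We use induction on $\dim Q$, the case of dimension $0$ being clear. The sheaf $\mathscr F$ has a finite filtration whose quotients are ideal sheaves on integral closed subschemes. So we may assume that $Q$ is integral and $\mathscr F=\cO_Q$. Both $\cN_1$ and $\cN_2$ embed in a very ample bundle $\cO(1)$, so it is enough to bound $h^0(Q',\epsilon(j))$. If $H\subset Q$ is a fixed hyperplane section, with inverse image~$H'$, then
\[
h^0(Q',\epsilon(j))\le h^0(Q',\epsilon(j-1))+h^0(H',\epsilon(j)).
\]
Moreover $h^0(Q',\epsilon(-1))=0$, as $Q'$ is reduced and has pure positive dimension. The claim follows by summation.
\end{proof}

\subsection{}\label{ssec:monomials}
Let $\cE$ be the $2g'$-th fibre power of the universal abelian scheme over~$\cA_0$. Choose a symmetric, rigidified, relatively very ample line bundle $\mathscr P$ on~$\cE$, and an integer $b>0$ such that $\mathscr P\otimes\omega^b$ gives an immersion $\cE\to\PP^N_{O_v}$. For $1\le j\le n$, the basis of the $r^{n_0+j}$-torsion defines a morphism
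\[
e_j\colon\cA_n\to\cE\subset\PP^N .
\]
As $\mathscr P$ is symmetric and rigidified, $e_j^*\cO(1)$ is the tensor product of $\omega^b$ with a line bundle of order dividing $r^{2(n_0+j)}$.

The extension $\C(S^{(j)})/\C(S^{(j-1)})$ has degree at most $\beta=r^{4g'^2}$, and is generated by the ratios of the coordinates of~$e_j$. It is therefore spanned by the monomials of degree at most $\beta$ in these ratios. It follows that the monomials of multidegree $(\beta,\dots,\beta)$ in the coordinates of $e_1,\dots,e_n$, divided by one of them, span $\C(S^{(n)})$ over $\C(S)$. Hence we can choose $\#\Delta_n$ such monomials that are linearly independent on~$S^{(n)}$. They are sections over $\cS_n$ of a line bundle $\cN=\omega^{b\beta n}\otimes\epsilon$, with $\epsilon$ of order dividing $r^{2(n_0+n)}$.

The points $e_j(x_{m,n})$ have small Weil height:
\begin{equation}\label{eq:height}
\operatorname{ht}\bigl(e_j(x_{m,n})\bigr)\le c\log(2m)\qquad(1\le j\le n).
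\end{equation}
Indeed, by the isogeny in \ref{ssec:xm}, the Faltings height of the underlying abelian variety is at most $c\log(2m)$. By Faltings's comparison of heights \cite{Fa}, the same bound holds for the height of its moduli point in~$\cA_0$. Finally, $e_j(x_{m,n})$ is a torsion point in its fibre. By the theorem of Silverman and Tate \cite[Thm.~A.1]{DGH}, the Weil height and the fibrewise canonical height on $\cE$ differ by at most a constant times the maximum of $1$ and the height of the base point.

\subsection{Proof of Proposition~\ref{prop:aux}.}
Let $\tilde Z_n\subset\cS_n$ be the closed subscheme defined by the $n^4$-th power of the ideal of~$Z_n$. Since $\cS_n\to\cS$ is \'etale, the graded pieces of its structure sheaf are the pull-backs to $Z_n$ of the $\cI^i/\cI^{i+1}$ with $i<n^4$. By Lemma~\ref{lem:count} and \eqref{eq:delta},
\[
\log\#H^0(\tilde Z_n,\cN)\le c\,n^c\,r^{-n}\,\#\Delta_n .
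\]
For large $n$ this is less than $\#\Delta_n\cdot\log2$. So two different subsets of the monomials chosen in \ref{ssec:monomials} have sums that agree on~$\tilde Z_n$. Their difference is a multihomogeneous polynomial~$f$, with at most $\#\Delta_n\le c^n$ terms and coefficients $\pm1$, that vanishes on $\tilde Z_n$ and is not identically zero on~$S^{(n)}$.

Let $y=\tau(x_{m,n})$. The image of $y$ in $\cA_n$ is defined over an extension of $k$ that is unramified at~$v$. As $\cS\to\cA_0$ is finite, $y$ itself is defined over an extension whose ramification index at $\bar v$ is at most~$c$. Its reduction lies in~$Z_n$. If the coordinates of each $e_j(y)$ are scaled to have maximum $\bar v$-adic absolute value~$1$, it follows that
\[
|f(y)|_{\bar v}\le|p|_{\bar v}^{\,n^4/c}.
\]
As $\tau$ is arbitrary, this estimate holds for $f(x_{m,n})$ at every place above~$v$. At all other places we use the triangle inequality. If $f(x_{m,n})\ne0$, the product formula and \eqref{eq:height} give
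\[
n^4/c\le\beta\sum_{j=1}^n\operatorname{ht}\bigl(e_j(x_{m,n})\bigr)+\log\#\Delta_n\le c\,n\log(2m).
\]
For large $n$ we conclude that $f(x_{m,n})=0$ whenever $m\le\exp(n^2)$.

Let $Y\subsetneq S$ be the image of the zero locus of $f$ on~$S^{(n)}$. The $r^{2(n_0+n)}$-th power of $f$ is a Siegel modular form on $\cA_{n,\C}$ of weight at most~$c^n$. By the Koecher principle it extends to the Baily--Borel compactification. Since $S^{(n)}\to S$ has degree at most~$c^n$, we get $\deg Y\le c^n$. \qed

\section{A zero estimate for Hecke translates}\label{sec:zero}

In this section we work over~$\C$. The Galois action plays no role. What we use instead is that $G$ is the Mumford--Tate group of~$h$.

\begin{lemma}\label{lem:distinct}
If $m\ne m'$, then $x_m$ and $x_{m'}$ have different images in every~$S_i$.
\end{lemma}

\begin{proof}
Suppose the images in $S_i$ agree. Then there is a $\gamma\in\cG_i(F)$ that fixes $h$ and satisfies $\gamma a_{m,i}\in a_{m',i}K$, where the index $i$ denotes the component in~$\cG_i$. The element $\gamma$ is an automorphism of the rational Hodge structure~$V'$, so it commutes with~$G$. Being $F$-linear, it commutes with~$G_F$, and so it is central in~$\cG_i$. Take a prime $\ell$ that divides exactly one of $m$ and~$m'$. Then $a_{\ell,i}$ lies in the product of $K_\lambda$ and a finite central subgroup. This is impossible, as $a_{\ell,i}$ generates an unbounded group.
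\end{proof}

For an irreducible closed subset $Y\subset S$, let $\Gamma_Y\subset\Gamma\subset\cG(F)$ be the image of the fundamental group of the smooth locus~$Y^\sm$. It is defined up to conjugacy in~$\Gamma$. We call $\ell\in\cL$ \emph{good} for $Y$ if $\Gamma_Y$ is dense in~$K_\lambda$.

\begin{lemma}\label{lem:good}
Let $Y\subset S$ be irreducible of degree~$D$, and suppose it contains two of the points~$x_m$. Then all but at most $(2D)^c$ primes in $\cL$ are good for~$Y$.
\end{lemma}

\begin{proof}
We first show that $\Gamma_Y$ is Zariski dense in the $F$-group~$\cG$. Apply Andr\'e's normality theorem \cite[Thm.~1]{An92} to the variation of Hodge structure $V'$ on a resolution of~$Y$. It shows that the identity component of the Zariski closure of $\Gamma_Y$ in $\bG$ is normalized by the generic Mumford--Tate group. The latter contains the Mumford--Tate group at a point~$x_m$, which is a $\bG(\Q)$-conjugate of the diagonal~$G$. Projecting along $\bG_F\to\cG$, we find that the identity component of the Zariski closure of $\Gamma_Y$ in $\cG$ is normal in~$\cG$. Suppose it does not contain~$\cG_i$. Then $\Gamma_Y$ has finite image in $\cG_i(F)$, so the map from a finite cover of $Y^\sm$ to $S_i$ lifts to a bounded domain. It is then constant, contrary to Lemma~\ref{lem:distinct}.

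Next we bound generators of~$\Gamma_Y$. Fix a finite cover of $S(\C)$ by open semi-algebraic sets, with trivializations of $X\to S$ over them. The transition functions take their values in a finite symmetric subset $\Xi\subset\Gamma$, which does not depend on~$Y$. The closure of $Y$ is cut out by forms of degree~$D$, scheme-theoretically at its smooth points. Taking sums of squares of absolute values of these forms and of their Jacobian minors, we describe $Y^\sm\subset S$ by one real equation and one real inequality, of degrees at most~$cD$. By the Oleinik--Petrovsky--Thom--Milnor bound \cite[Ch.~7]{BPR}, the intersections of $Y^\sm$ with our open sets have at most $(2D)^c$ connected components in total. These components form an open cover of $Y^\sm$ by connected sets on which the covering is trivialized. A spanning tree in its nerve shows that $\Gamma_Y$ has a symmetric generating set $\Xi_Y\ni1$ consisting of words of length at most $(2D)^c$ in~$\Xi$.

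Let $\mathfrak g=\bigoplus_{i\in I}\mathfrak g_i$ be the Lie algebra of~$\cG$. The algebra $\mathfrak E=\bigoplus_i\End(\mathfrak g_i)$ is spanned by $\Ad(\cG)$; let $a$ be its dimension. By Jordan's theorem there is an integer $e\geq1$ such that, for every~$\ell$, the $e$-th powers commute in any subgroup of $\GL_{\dim\mathfrak g}(\F_\ell)$ of order prime to~$\ell$. With respect to a fixed basis of $\mathfrak E$, put
\[
\varphi(\gamma_1,\dots,\gamma_a)=\det\bigl(\Ad\gamma_1^e,\dots,\Ad\gamma_a^e\bigr).
\]
As the $e$-th power map is dominant, $\varphi$ is a non-zero regular function on~$\cG^a$. Its right translates span a finite-dimensional space~$\mathscr D$. We now use the escape argument of \cite{EMO}. Let $\mathscr D_j\subset\mathscr D$ be the subspace of functions that vanish on all $a$-tuples of words of length at most $j$ in~$\Xi_Y$. If $\mathscr D_j=\mathscr D_{j+1}$, this space is stable under $\Gamma_Y^a$, hence is zero by Zariski density. So $\mathscr D_j=0$ for $j=\dim\mathscr D$. We obtain $\gamma_1,\dots,\gamma_a\in\Gamma_Y$, of length at most $(2D)^c$ in~$\Xi$, with $\varphi(\gamma_1,\dots,\gamma_a)\ne0$. This element of $F$ has logarithmic height at most $(2D)^c$. It is therefore a unit at all but at most $(2D)^c$ primes.

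Let $\ell\in\cL$ be larger than a suitable constant, and such that this element is a unit at~$\lambda$. Let $\bar\Gamma\subset\cG(\F_\ell)$ be the reduction of~$\Gamma_Y$. The $e$-th powers of its elements span the reduction of~$\mathfrak E$. By the choice of~$e$, the image of $\bar\Gamma$ in each $\GL(\mathfrak g_{i,\F_\ell})$ has order divisible by~$\ell$. So the span of the logarithms of the elements of order $\ell$ in $\bar\Gamma$ projects non-trivially to each $\mathfrak g_{i,\F_\ell}$. This span is stable under~$\mathfrak E$, and hence equals $\mathfrak g_{\F_\ell}$. By Nori's theorem \cite[Thm.~B]{Nori}, $\bar\Gamma$ contains the subgroup of $\cG(\F_\ell)$ generated by the elements of order~$\ell$. This is all of $\cG(\F_\ell)$, because $\cG$ is simply connected. Finally, for large~$\ell$, no proper closed subgroup of $K_\lambda$ surjects onto $\cG(\F_\ell)$ \cite[Window~9]{LS}. So $\ell$ is good for~$Y$.
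\end{proof}

\subsection{}\label{ssec:Hecke}
For $\ell\in\cL$, let $S(\ell)$ be defined like~$S$, with $K\cap a_\ell Ka_\ell^{-1}$ in place of~$K$. There are finite \'etale maps $p_1,p_2\colon S(\ell)\to S$, sending $[h',a]$ to $[h',a]$ and to $[h',aa_\ell]$. They have degree at most~$\ell^c$. They extend to finite maps of the Baily--Borel compactifications, with $p_1^*\omega\cong p_2^*\omega$. For a closed subset $Y\subset S$ put $\Theta_\ell Y=p_1(p_2^{-1}Y)$. By the projection formula and B\'ezout's inequality,
\begin{equation}\label{eq:bezout}
\deg(Y\cap\Theta_\ell Y)\le\ell^c(\deg Y)^2 .
\end{equation}
If $\ell\nmid m$ and $x_{m\ell}\in Y$, then $x_m\in\Theta_\ell Y$.

\begin{lemma}\label{lem:cut}
Let $Y,Y'\subsetneq S$ be irreducible, with $\dim Y'\le\dim Y$. If $\ell$ is good for both, then $Y\not\subset\Theta_\ell Y'$.
\end{lemma}

\begin{proof}
The monodromy groups act transitively on the fibres of $p_1$ and~$p_2$, so $p_1^{-1}Y$ and $p_2^{-1}Y'$ are irreducible. If $Y\subset\Theta_\ell Y'$, comparing dimensions gives $p_1^{-1}Y=p_2^{-1}Y'$. The inverse image of this set in $X\times\bG(\Af)$ is closed. It is stable on the left under $\bG(\Q)$, and on the right under both $K$ and $a_\ell Ka_\ell^{-1}$.

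In each factor $\cG_i(F_\lambda)$ these two groups give distinct maximal compact subgroups, because the normalizer of $K_\lambda$ is compact and $a_{\ell,i}$ generates an unbounded group. An unbounded open subgroup of $\cG_i(F_\lambda)$ is the whole group \cite{Pr}. So our set is stable under $\cG(F_\lambda)$. By strong approximation with respect to~$\lambda$ \cite[Thm.~7.12]{PR}, the set $\bG(\Q)\cG(F_\lambda)$ is dense in $\bG(\R)\times\bG(\Af)$. Hence $Y=S$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:zero}.}
Let $c_0$ be a large constant, to be fixed below. By \eqref{eq:thick} there is a constant $\kappa_0$ with the following property. There are sequences $D_0<D_1<\dots<D_d\le D_0^{\kappa_0}$, with $D_0$ arbitrarily large, such that
\[
D_{j+1}\ge D_j^{c_0}\quad\text{and}\quad\#\bigl(\cL\cap[1,D_{j+1}]\bigr)\ge D_{j+1}^{1/2}\qquad(0\le j<d).
\]
Indeed, a set of integers of positive upper density has as many elements as we wish in infinitely many intervals of some fixed length.

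Take $D=D_0$ and $\kappa=d\kappa_0$. Suppose that $Y_0\subsetneq S$ has degree at most $D$ and contains all $x_m$ with $m\le D^\kappa$. Starting from $\cB_0=\emptyset$, we construct closed subsets $Y_j\subset S$ and finite sets of primes~$\cB_j$, for $0\le j<d$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\dim Y_j<d-j$, and $\deg Y_j+\#\cB_j\le D_j^c$ with $c$ independent of~$c_0$;
\item $x_m\in Y_j$ whenever $m$ is a product of at least one and at most $d-j$ distinct primes from $(\cL\cap[1,D_d])\setminus\cB_j$.
\end{enumerate}

Suppose that $Y_j$ and $\cB_j$ are given. Delete from $Y_j$ every irreducible component that contains $x_m$ for at most one $m>1$. If a deleted component contains such a point, add a prime factor of $m$ to~$\cB_j$. This preserves (a) and~(b), and Lemma~\ref{lem:good} applies to all remaining components. At most $D_j^c$ primes lie in $\cB_j$ or fail to be good for one of these components. If $c_0$ is large enough, we can therefore choose $\ell\in\cL\setminus\cB_j$, with $\ell\le D_{j+1}$, that is good for all of them.

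By~(b) we have $x_\ell\in Y_j$, so $Y_j$ is not empty. Its components contain at least two points, so $\dim Y_j>0$. For $j=d-1$ this contradicts~(a). For $j<d-1$ put
\[
Y_{j+1}=Y_j\cap\Theta_\ell Y_j,\qquad\cB_{j+1}=\cB_j\cup\{\ell\}.
\]
By Lemma~\ref{lem:cut}, no component of $Y_j$ of maximal dimension lies in $\Theta_\ell Y_j$. With \eqref{eq:bezout} this gives~(a), and (b) follows from the last sentence of~\ref{ssec:Hecke}. So we reach the contradiction after at most $d$ steps. This proves the proposition, and with it Theorem~C. \qed

\section{Application to the Mumford--Tate conjecture}\label{sec:appl}

We need a form of Faltings's theorem that is insensitive to twists by characters. Twisting arguments of this kind are used in \cite{Va} and~\cite{Co}.

\begin{lemma}\label{lem:twist}
Let $k$ be a number field, and let $W$ and $W'$ be irreducible constituents of the $G$-module~$V_{\Qbar}$. If they are isomorphic as representations of $G_\ell^\der$, then they are isomorphic as representations of~$G^\der$.
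\end{lemma}

\begin{proof}
By \ref{ssec:facts}(a) we have $W\cong W'\otimes\chi$ as representations of~$G_\ell$, for some character $\chi$ of~$G_\ell$. Let $N=\dim W$, and let $\delta=\det W/\det W'$. This is a character of $G$ that restricts to~$\chi^N$. By \ref{ssec:facts}(d), for every class $\nu\in\cM$ the number $\langle\delta,\nu\rangle/N$ is an integer, and the weights of $\nu$ on~$W'$, shifted by this integer, lie in $\{0,1\}$.

Let $T\to G^\ab$ be the isogeny of $\Q$-tori obtained by adjoining to the character group of $G^\ab$ the Galois conjugates of $\chi^\sharp=\delta^{1/N}$. Let $G^\sharp$ be the identity component of $G\times_{G^\ab}T$. By the integrality just noted, $h$ lifts to~$G^\sharp$, which is then the Mumford--Tate group of the lift. Choose a $\Q$-representation of $G^\sharp$ whose constituents are the Galois conjugates of $W'\otimes\chi^\sharp$. It is a polarizable Hodge structure of type $(-1,0)+(0,-1)$, so it is the homology of a complex abelian variety~$B$. The morphism of Shimura varieties induced by $G^\sharp\to G$ is finite and defined over~$\Qbar$. Hence $B$ is defined over a number field.

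Let $G^\sharp_\ell$ be the identity component of the inverse image of $G_\ell$ in $G^\sharp_{\Q_\ell}$. Its image in $\GL(H_1(A\times B,\Q_\ell))$ is the connected monodromy group of $A\times B$. On $G_\ell^\sharp$ the characters $\chi$ and $\chi^\sharp$ have the same $N$-th power, so they are equal. Thus $W\cong W'\otimes\chi^\sharp$ as representations of~$G_\ell^\sharp$. By \ref{ssec:facts}(a) for $A\times B$, they are isomorphic as representations of~$G^\sharp$, and the lemma follows.
\end{proof}

\subsection{}\label{ssec:reduce}
We turn to Theorem~A. Assertions (i) and (ii) follow from the equality $G_\ell=G_{\Q_\ell}$ by \cite[Theorem~A]{CM}, so we only have to prove this equality. There is a specialization of $A$ to a number field with the same Mumford--Tate group \cite[\S5]{An96}, and its monodromy group is contained in~$G_\ell$. So we may assume that $k$ is a number field. If $G$ is a torus, \ref{ssec:facts}(b) gives the result.

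For each $\Q$-simple factor of $G^\ad$, Deligne's construction \cite[2.3.10]{De79} yields an abelian variety over a number field whose adjoint Mumford--Tate group, with its Hodge structure, is that factor. By \cite[Prop.~1.6.1]{Va}, the conjecture for $A$ is equivalent to the conjecture for the product of these abelian varieties. By \cite{Co}, it suffices to prove it for each of them. The types $\mathrm B_n$ and $\mathrm D_n^\R$ are covered by \cite[Thm.~1.3.4]{Va}.

We may therefore assume that $G^\ad$ is $\Q$-simple, of type $\mathrm A$, $\mathrm C$ or~$\mathrm D^{\mathbb H}$, and not exceptional. Write $G^\ad_{\Qbar}=\prod_iG_i$. Deligne's construction allows us to assume further that the constituents of $V_{\Qbar}$, restricted to $G^\der$, are precisely the standard representations $W_i$ of the classical groups covering the~$G_i$, together with their duals. Let $N=\dim W_i$.

In type $\mathrm D_4^{\mathbb H}$ the word ``standard'' needs a comment. The non-trivial components in $G_i$ of the classes in $\cM$ are then the minuscule cocharacters attached to exactly two ends of the Dynkin diagram, and $W_i$ is attached to the third end.

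\subsection{Proof of Theorem A.}
We keep the assumptions of~\ref{ssec:reduce}. A geometrically simple factor of $A$ has adjoint Mumford--Tate group~$G^\ad$. So by Theorem~C we can choose $\ell$ such that the image $H_i$ of $G_\ell$ in each $G_i$ has a simple Lie algebra. By \ref{ssec:facts}(a), this Lie algebra acts irreducibly on~$W_i$. By \ref{ssec:facts}(d), the group $H_i$ meets the $i$-th component of every class in~$\cM$. Some of these components are non-trivial, and those have exactly two weights on~$W_i$.

Irreducible representations of simple Lie algebras that admit such a cocharacter are classified; see \cite[1.3.9]{De79} or \cite[Table~4.2]{Pi}. The pair $(H_i,W_i)$ is, up to isogeny, one of the following:
\begin{enumerate}[label=(\arabic*)]
\item $\SL_N$, $\Sp_N$ or $\SO_N$ in its standard representation;
\item $\SL_n$ acting on $\bigwedge^s$, with $n\ge5$ and $2\le s\le n-2$, the two weights having multiplicities $\binom{n-1}{s-1}$ and $\binom{n-1}s$;
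\item a group of type $\mathrm B_j$ or $\mathrm D_{j+1}$ in a spin or half-spin representation of dimension~$2^j$, with $j\ge4$, the two weights having equal multiplicities;
\item a group of type $\mathrm B_3$ in its spin representation, which is orthogonal of dimension~$8$.
\end{enumerate}
The representation in (2) is self-dual only for $n=2s$. It is then symplectic for odd $s$ and orthogonal for even~$s$. In~(3), type $\mathrm B_j$ is symplectic for $j\equiv1,2$ and orthogonal for $j\equiv0,3$ modulo~$4$. Type $\mathrm D_{j+1}$ is symplectic for $j\equiv1$, orthogonal for $j\equiv3$, and not self-dual for even~$j$.

In type $\mathrm C$ the representation $W_i$ is symplectic, and in type $\mathrm D^{\mathbb H}$ it is orthogonal. In type $\mathrm A$ with $N\ge3$ it is not self-dual for~$H_i$, by Lemma~\ref{lem:twist} applied to $W_i$ and its dual. Also, in type~$\mathrm A$, the signature of any non-compact real factor is the pair of multiplicities on $W_i$ of some class in~$\cM$. It follows that in cases (2) and (3) the group $G^\ad$ would be exceptional. In case~(4) it would be of type $\mathrm D_4^{\mathbb H}$, and $H_i$ would contain two non-conjugate non-trivial minuscule cocharacters; but $\mathrm B_3$ has only one class of those. So we are in case~(1), and $H_i=G_i$.

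Suppose that $G_\ell\to\prod G_i$ is not surjective. By Goursat's lemma for products of simple groups, there are indices $i\ne i'$ such that the image in $G_i\times G_{i'}$ is the graph of an isomorphism. This isomorphism takes $W_i$ to $W_{i'}$ or its dual. That is automatic except in type~$\mathrm D_4$, where it holds because, by \ref{ssec:facts}(d), the isomorphism matches the components of the classes in~$\cM$. We obtain two constituents that are isomorphic for $G_\ell^\der$ but not for~$G^\der$, contrary to Lemma~\ref{lem:twist}. Hence $G_\ell$ surjects onto~$G^\ad$. By \ref{ssec:facts}(b) and~(c), $G_\ell=G_{\Q_\ell}$ for all~$\ell$. \qed

\subsection{Proof of Theorem B.}
(i) Every $\Q$-simple factor of $G^\ad$ occurs in the adjoint Mumford--Tate group of a simple factor of~$A_\C$. So let $A_\C$ be simple, and suppose $G^\ad$ has an exceptional factor, with $N$ as in the table. We show that $g$ has one of the excluded divisors.

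The constituents of $V_{\Qbar}$ are Galois conjugate. Each is of the form $W\otimes W'$, where $W$ is a non-trivial representation of one absolutely simple factor of the exceptional group, and $W'$ is a representation of the remaining factors. The classes in $\cM$ have at most two weights on~$W$. For the types and signatures in the table, this forces $W$ to be the standard representation or its dual \cite[1.3.9]{De79}. So $N$ divides~$2g$.

In type $\mathrm C$ we conclude that $g$ is divisible by $N/2$, which is $\binom{2s-1}s$ with $s\ge3$, or $2^{j-1}$ with $j\ge5$. In types $\mathrm A$ and $\mathrm D^{\mathbb H}$ we claim that $N$ divides~$g$. This is clear if $\dim W'$ is even. If $\dim W'$ is odd, the constituents carry no non-zero alternating form invariant under~$G^\der$. As $V$ is symplectic, their number is then even, and the claim follows.

(ii) Here $V_\C$ is irreducible, so it is a tensor product of non-trivial representations of all the simple factors. The Hodge cocharacter has only two weights, so exactly one real factor is non-compact. Hence $G^\ad$ is $\Q$-simple, and the tensor factors are Galois conjugate. As $V$ is symplectic, they are symplectic and their number $e$ is odd. If $G^\ad$ is exceptional, the tensor factors are standard, as in~(i). So the type is $\mathrm C_{N/2}$ and $2g=N^e$, which is the excluded case. \qed

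\begin{example}
Let $A$ be a fourfold with $\End(A_\C)=\Z$. By Theorem~B, its Galois representation is of Mumford's type if and only if its Hodge structure is. If $A$ is not one of Mumford's fourfolds, then $G=\GSp_8$. This group gives a Hodge-maximal structure \cite[\S5]{CM}, so the image of $\rho$ is open in $\GSp_8(\Af)$.

More generally, consider abelian varieties with $\End(A_\C)=\Z$ and $g\le1000$. Pink's theorem omits eleven dimensions. Theorem~B settles $g=4$, $64$, $108$, $500$ and~$864$, and leaves $g=10$, $16$, $32$, $126$, $256$ and~$512$. For geometrically simple abelian varieties of dimension $g\le30$, with arbitrary endomorphism ring, only $g=10$, $15$, $16$, $20$, $21$, $28$ and $30$ are left.
\end{example}

\begin{remark}\label{rem:left}
The proof of Theorem~A shows that a counterexample to the Mumford--Tate conjecture would give rise to one in which, for infinitely many~$\ell$, the monodromy group acts on the standard representation of an exceptional factor as in case (2) or~(3) above. The smallest possibilities are $\bigwedge^3\SL_6\subset\Sp_{20}$, and $\bigwedge^2\SL_5\subset\SL_{10}$ with signature $(4,6)$, both with $g=10$. We do not know how to exclude them. The argument of Section~\ref{sec:aux} needs an endomorphism modulo $v$ that commutes with a normal subgroup of $G_\ell$ but not with the corresponding factor of~$G$. If that normal subgroup acts irreducibly on the standard representation, Schur's lemma leaves no such endomorphism.
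\end{remark}

\end{document}
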